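\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\vA}{\mathcal{A}}
\newcommand{\vN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\DeclareMathOperator{\Sp}{Sp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\title{\sc An Optimal Decay Inequality for Hilbert Space Semigroups and Exact Rates for Pointwise Damping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
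\maketitle

\begin{abstract}
We prove that a bounded semigroup on a Hilbert space whose generator satisfies $\|(is-\vA)^{-1}\|\le M(|s|)$ obeys $\|e^{t\vA}\vA^{-k}\|\le C\sup_{s\ge1}s^{-k}e^{-t/M(s)}$. The nondecreasing function $M$ is arbitrary, and the rate is optimal for each $M$. This rate was known for normal semigroups, and for functions $M$ of positive increase. We deduce a decay estimate for damped wave-like equations from a weak observability inequality with an arbitrary weight. For strings and beams damped at any irrational point $a$, we go further and find an asymptotic equivalent of the decay. For the string with fixed ends, it is $\max_{n\ge1}(n\pi)^{-k}e^{-t\sin^2(n\pi a)}$.
\end{abstract}

{\let\thefootnote\relax
\footnotetext{2020 Mathematics Subject Classification: 47D06, 93D15 (35B40, 35L05, 11J06)}
\footnotetext{Key Words: damped equations, resolvent estimate, optimal decay, pointwise stabilization}}

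\tableofcontents

\section{Introduction}

The subject of this paper is the true rate of decay of smooth solutions to weakly damped equations, when the strength of the damping depends on the frequency in an irregular way.
\medskip

The model case is a string damped at an irrational point $a\in(0,1)$,
\begin{equation}\label{wave}
u_{tt}-u_{xx}+\delta_au_t(t,a)=0\ \text{ in }(0,\infty)\times(0,1),\qquad u(t,0)=u(t,1)=0.
\end{equation}
Let $S(t)=e^{t\vA}$ be its semigroup on the energy space. The largest energy at time $t$ of a solution with $\|\vA^k(u^0,u^1)\|\le1$ is $\frac12\|S(t)\vA^{-k}\|^2$. The damper acts on the $n$-th mode with strength $\sin^2(n\pi a)$, and this sequence may approach $0$ very erratically.

B\'egout and Soria \cite{BS} obtained an explicit upper bound for $\|S(t)\vA^{-1}\|$ at every irrational $a$. They replace the sequence by its lower convex envelope, prove an interpolation inequality for non-homogeneous weights, and iterate a weak observability inequality as in Ammari and Tucsnak \cite{AT}. If the modes did not interact, the rate would be $\max_n(n\pi)^{-k}e^{-t\sin^2(n\pi a)}$, which can be far smaller than their bound (Remark~\ref{compare}). The question is therefore whether the interaction between frequencies can slow down the decay.
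\medskip

This question makes sense for any bounded semigroup on a Hilbert space. Suppose that
\begin{equation}\label{resM}
\forall s\in\R,\quad\|(is-\vA)^{-1}\|\le M(|s|),
\end{equation}
where $M:[0,\infty)\to(0,\infty)$ is nondecreasing. We shall prove that
\begin{equation}\label{main}
\forall t\ge0,\quad\|S(t)\vA^{-k}\|\le C\sup_{s\ge1}\frac{e^{-t/M(s)}}{s^k}.
\end{equation}
Nothing else is required of $M$, and no constant is lost in the exponent. For every $M$, a diagonal semigroup attains this rate at all times.
\medskip

Decay under \eqref{resM} has been much studied. Take $k=1$ and $M$ continuous and unbounded. Batty and Duyckaerts \cite{BD} proved, on any Banach space, the rate $1/M_{\log}^{-1}(ct)$, where $M_{\log}(s)=M(s)\big(\log(1+s)+\log(1+M(s))\big)$. On Hilbert spaces the rate $1/M^{-1}(t)$ was obtained by Borichev and Tomilov \cite{BT} for powers, and by Batty, Chill and Tomilov \cite{BCT} for some regularly varying functions. Rozendaal, Seifert and Stahn \cite{RSS} extended it to all $M$ of \emph{positive increase}, meaning that $M(\lambda s)\ge c\lambda^\alpha M(s)$ for some $c,\alpha>0$ and all $\lambda,s\ge1$.

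For other $M$, Theorem~4.1 of \cite{RSS} gives a bound in terms of an auxiliary function. Theorem~4.4 of \cite{RSS} identifies the rate of \emph{normal} semigroups as $1/M_{\max}^{-1}(t)$, where $M_{\max}(s)=\max_{1\le\lambda\le s}M(s/\lambda)\log\lambda$. This is exactly the supremum in \eqref{main} (Remark~\ref{Mmax}), so \eqref{main} removes the normality assumption from the upper bound. For constant $M$ and $k=0$, \eqref{main} is, apart from the value of $C$, the sharp Gearhart--Pr\"uss theorem of Wei \cite{Wei} and of Helffer and Sj\"ostrand \cite{HS}.

Positive increase is a real restriction in problems with small divisors. For a hyperbolic system akin to \eqref{wave}, Arora, Schwenninger, Vukusic and Waurick \cite{ASVW} showed that the optimal $M$ lacks this property for almost every value of the parameter.
\medskip

For \eqref{wave} itself we also determine the constant. For every irrational $a$ and every $k\ge1$,
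\begin{equation}\label{exact}
\|S(t)\vA^{-k}\|\sim\max_{n\ge1}\frac{e^{-t\sin^2(n\pi a)}}{(n\pi)^k},\quad\text{as }t\to\infty.
\end{equation}

Section~\ref{ineq} contains the general inequality (Theorems~\ref{thm1} and \ref{thm2}), and Section~\ref{opt} shows that it is optimal. In Section~\ref{appl} we apply it to weakly observable equations (Theorem~\ref{thmobs}) and prove \eqref{exact} (Theorem~\ref{thmwave}). Section~\ref{others} gives the exact rates for the two other models of \cite{BS}, the string with mixed boundary condition and the Bernoulli--Euler beam.
\medskip

All Hilbert spaces are complex, with inner products linear in the first variable. The spectrum is denoted by $\Sp$, and the distance from $x\in\R$ to $\Z$ by $\|x\|_\Z$. We write $f\sim g$ when $f/g\to1$. The letters $c$ and $C$ stand for positive constants which may change from line to line.

\section{A decay inequality}\label{ineq}

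Let $\vA$ generate a $C_0$-semigroup $(S(t))_{t\ge0}$ on a Hilbert space $X$, with $\|S(t)\|\le K$ for all $t\ge0$. We set $R(z)=(z-\vA)^{-1}$ and, for $s\in\R$,
\[
m(s)=\|R(is)\|^{-1}\ \text{ if }is\notin\Sp(\vA),\qquad m(s)=0\ \text{ otherwise}.
\]
Our first statement involves two arbitrary weights. The function $m$ measures the damping, and a function $h$ measures the smoothness of the data.

\begin{thm}\label{thm1}
Let $\beta>0$ and $t\ge1/\beta$. Let $\sigma$ be a complex Borel measure on $[0,\infty)$ with $\int e^{\tau/t}d|\sigma|(\tau)<\infty$, and set
\begin{gather*}
h(z)=\int e^{\tau z}d\sigma(\tau),\qquad h(\vA)x=\int S(\tau)x\,d\sigma(\tau),\\
h^*(s)=\sup\big\{|h(z)|;\ \Re z\le1/t,\ |\Im z-s|\le2\beta\big\}.
\end{gather*}
Then, with an absolute constant $C$,
\[
\|S(t)h(\vA)\|\le CK^4\sup_{s\in\R}h^*(s)\,e^{-t\min\{m(s),\beta\}}.
\]
\end{thm}

\begin{thm}\label{thm2}
Assume that $0\notin\Sp(\vA)$ and let $k\ge0$ be an integer. Then, with $C_k$ depending only on $k$,
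\begin{equation}\label{thm2-1}
\forall t\ge0,\quad\|S(t)\vA^{-k}\|\le C_kK^4\sup_{s\in\R}\frac{e^{-tm(s)}}{(m(0)+|s|)^k}.
\end{equation}
In particular, \eqref{resM} implies \eqref{main} with $C=C(k,K,M(0))$. These estimates hold for all real $k\ge0$ if $\vA^{-k}$ is replaced by $(2m(0)-\vA)^{-k}$.
\end{thm}

We shall write $S(t)$ as an integral of $R(z)^2$ and apply the Cauchy--Schwarz inequality, as in the generation theorem of Gomilko \cite{Go} and Shi and Feng \cite{SF}. In the right half-plane, the Laplace representation of the resolvent and Plancherel's theorem give
\begin{equation}\label{planch}
\forall\xi>0,\quad\xi\|R(\xi+is)\|\le K,\qquad\xi\int_\R\|R(\xi+is)x\|^2ds\le\pi K^2\|x\|^2.
\end{equation}
The key lemma says that, locally in frequency, both estimates persist when the imaginary axis is moved to the left by the full amount allowed by $m$. For $j\in\Z$, let $I_j=[j,j+1]$ and $J_j=[j-1,j+2]$.

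\begin{lem}\label{local}
Let $\mu\in[0,1]$ be such that $m\ge\mu$ on $J_j$, and let $\xi>-\mu$. Then $\xi+iJ_j$ does not meet $\Sp(\vA)$, and
\begin{gather}
\label{loc1}\forall s\in J_j,\quad(\xi+\mu)\|R(\xi+is)\|\le3K,\\
\label{loc2}\forall x\in X,\quad(\xi+\mu)\int_{I_j}\|R(\xi+is)x\|^2ds\le96\pi K^2\|x\|^2.
\end{gather}
\end{lem}

\begin{proof}
By \eqref{planch} we may assume that $\mu>0$. For $\xi\le0$, the first assertion and \eqref{loc1} follow from the Neumann series at $is$. For $\xi>0$, the identity $R(\xi+is)=R(is)(I-\xi R(\xi+is))$ gives $\mu\|R(\xi+is)\|\le1+K$. Adding the first estimate of \eqref{planch}, we get \eqref{loc1}.

If $\xi\ge\mu/2$, then \eqref{loc2} follows from \eqref{planch}. If $\xi<\mu/2$, then $\xi+\mu\le3(\mu-|\xi|)$. So it remains to prove that
\begin{equation}\label{loc3}
\forall\xi\in(-\mu,\mu),\quad(\mu-|\xi|)\int_{I_j}\|R(\xi+is)x\|^2ds\le32\pi K^2\|x\|^2.
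\end{equation}

\noindent{\bf Step 1.} A nonnegative harmonic function.\\
The function $z\mapsto\langle R(z)x,R(-\bar z)x\rangle$ is holomorphic on an open set containing $(-\mu,\mu)+iJ_j$. Hence
\[
P(\xi,s)=\Re\langle y_+,y_-\rangle,\quad\text{where }y_\pm=R(\pm\xi+is)x,
\]
is harmonic there, and it is even in $\xi$. Since $(is-\vA)y_\pm=x\mp\xi y_\pm$, we have
\[
(is-\vA)(y_+-y_-)=-\xi(y_++y_-).
\]
Thus $\mu\|y_+-y_-\|\le|\xi|\,\|y_++y_-\|$ for $s\in J_j$. Squaring and expanding,
\[
(\mu^2-\xi^2)\big(\|y_+\|^2+\|y_-\|^2\big)\le2(\mu^2+\xi^2)P(\xi,s).
\]
As $\mu^2+\xi^2\le\mu(\mu+|\xi|)$, we obtain
\begin{equation}\label{pos}
0\le(\mu-|\xi|)\|R(\xi+is)x\|^2\le2\mu P(\xi,s)\quad\text{on }(-\mu,\mu)\times J_j.
\end{equation}

\noindent{\bf Step 2.} Comparison with the imaginary axis.\\
Let $\kappa=\pi/3$, $\psi(s)=\sin(\kappa(s-j+1))$ and $N(\xi)=\int_{J_j}P(\xi,s)\psi(s)\,ds$. We use $P_{\xi\xi}=-P_{ss}$ and integrate twice by parts. Since $P\ge0$,
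\[
N''(\xi)=\kappa^2N(\xi)-\kappa\big(P(\xi,j-1)+P(\xi,j+2)\big)\le\kappa^2N(\xi).
\]
So $N'(\xi)\cosh(\kappa\xi)-\kappa N(\xi)\sinh(\kappa\xi)$ is nonincreasing. It vanishes at $0$ because $N$ is even. Therefore $N(\xi)/\cosh(\kappa\xi)$ is largest at $0$, and $N(\xi)\le\cosh(\pi/3)N(0)\le2N(0)$.

\noindent{\bf Step 3.} End of the proof.\\
For $s\in J_j$, the identity $R(is)=(I+\mu R(is))R(\mu+is)$ gives
\[
P(0,s)=\|R(is)x\|^2\le4\|R(\mu+is)x\|^2.
\]
By \eqref{planch}, $\mu N(0)\le4\pi K^2\|x\|^2$. Since $\psi\ge\frac12$ on $I_j$, \eqref{pos} bounds the left-hand side of \eqref{loc3} by $4\mu N(\xi)\le8\mu N(0)$. This proves \eqref{loc3}.
\end{proof}

We next add up these local estimates along a staircase. Given $\eps\in(0,1]$, set
\[
\mu_j=\inf_{s\in J_j}\min\{m(s),1\},\qquad\xi_j=\eps-\mu_j.
\]
Let $\Gamma_j$ be the horizontal segment from $\xi_{j-1}+ij$ to $\xi_j+ij$, followed by the vertical segment from $\xi_j+ij$ to $\xi_j+i(j+1)$. Let $\Gamma$ be the path formed by all the $\Gamma_j$.

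\begin{lem}\label{stair}
The path $\Gamma$ does not meet $\Sp(\vA)$ and, with an absolute constant $C$,
\[
\forall x\in X,\quad\int_\Gamma\big(\|R(z)x\|^2+\|R(z)^*x\|^2\big)|dz|\le\frac{CK^4}{\eps}\|x\|^2.
\]
\end{lem}

\begin{proof}
On the vertical part of $\Gamma_j$ we use \eqref{loc2} with $\mu=\mu_j$. On the horizontal part, $\Im z=j\in J_{j-1}\cap J_j$. So \eqref{loc1} applies there with $\mu=\max\{\mu_{j-1},\mu_j\}$, and $\Re z+\mu\ge\eps$. The integral of $\|R(z)\|^2$ over this part is then at most $9K^2\int_\eps^\infty r^{-2}dr$. Altogether,
\begin{equation}\label{piece}
\forall y\in X,\quad\int_{\Gamma_j}\|R(z)y\|^2|dz|\le\frac{CK^2}\eps\|y\|^2.
\end{equation}
Let $x_j=R(1+ij)x$. The resolvent identity reads
\begin{equation}\label{resid}
R(z)x=x_j+(1+ij-z)R(z)x_j.
\end{equation}
The length of $\Gamma_j$ is at most $2$, and $|1+ij-z|\le3$ on it. Applying \eqref{piece} to $x_j$, we get
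\[
\int_{\Gamma_j}\|R(z)x\|^2|dz|\le\frac{CK^2}\eps\|x_j\|^2.
\]
Now $x_j=\int_0^{2\pi}e^{-ij\tau}f(\tau)d\tau$, where $f(\tau)=\sum_{l\ge0}e^{-\tau-2\pi l}S(\tau+2\pi l)x$ has norm at most $2K\|x\|$. By Parseval's identity,
\begin{equation}\label{pars}
\sum_{j\in\Z}\|x_j\|^2\le16\pi^2K^2\|x\|^2.
\end{equation}
This gives the estimate for $R(z)x$. The one for $R(z)^*x=(\bar z-\vA^*)^{-1}x$ is the same estimate for the adjoint semigroup. Indeed, its function $m$ is $s\mapsto m(-s)$, so its staircase is the complex conjugate of $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Replacing $\vA$, $t$ and $h$ by $\vA/\beta$, $\beta t$ and $h(\beta\,\cdot)$, we may assume that $\beta=1$. Let $\eps=\frac1{2t}$, let $x,y\in X$, and denote by $\Theta$ the supremum in the statement.

The Laplace transform of $\tau\mapsto\tau\langle S(\tau)x,y\rangle$ is $\langle R(z)x,R(z)^*y\rangle$. It is integrable on the line $\Re z=\eps$, by \eqref{planch} for $\vA$ and $\vA^*$. Fourier inversion gives
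\[
\forall\tau>0,\quad\langle S(\tau)x,y\rangle=\frac1{2\pi i}\int_{\Re z=\eps}\frac{e^{\tau z}}\tau\langle R(z)x,R(z)^*y\rangle\,dz.
\]
By Fubini's theorem,
\begin{equation}\label{rep}
\langle S(t)h(\vA)x,y\rangle=\frac1{2\pi i}\int_{\Re z=\eps}F(z)\langle R(z)x,R(z)^*y\rangle\,dz,
\end{equation}
where
\[
F(z)=\int\frac{e^{(t+\tau)z}}{t+\tau}d\sigma(\tau)=\int_0^\infty e^{t(z-r)}h(z-r)\,dr
\]
is bounded and holomorphic for $\Re z<1/t$.

The region between $\Gamma$ and the line $\Re z=\eps$ is the union of the rectangles $[\xi_j,\eps]+iI_j$. On the $j$-th one, $\|R(z)\|\le3K/\eps$ by \eqref{loc1}, and so $\|R(z)x\|\le(1+9K/\eps)\|x_j\|$ by \eqref{resid}. This tends to $0$ as $|j|\to\infty$, by \eqref{pars}. Cauchy's theorem thus allows us to replace the line by $\Gamma$ in \eqref{rep}.

For each $z\in\Gamma$ there is $j$ such that $\Im z\in I_j$ and $\Re z\le\xi_j$. Every $s\in J_j$ satisfies $|\Im z-s|\le2$, whence
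\[
|F(z)|\le\frac{e^{t\xi_j}}t\inf_{J_j}h^*=\frac{\sqrt e}t\Big(\sup_{s\in J_j}e^{-t\min\{m(s),1\}}\Big)\inf_{J_j}h^*\le\frac{\sqrt e}t\,\Theta.
\]
By the Cauchy--Schwarz inequality and Lemma~\ref{stair},
\[
|\langle S(t)h(\vA)x,y\rangle|\le\frac{CK^4}{t\eps}\,\Theta\|x\|\|y\|=2CK^4\Theta\|x\|\|y\|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $\beta=m(0)$, let $k\ge0$ be real, and take $h(z)=(2\beta-z)^{-k}$. This corresponds to the measure with density proportional to $\tau^{k-1}e^{-2\beta\tau}$, or to $\delta_0$ if $k=0$.

If $t<1/\beta$, then $\|S(t)h(\vA)\|\le K(2\beta)^{-k}$, while the term $s=0$ in \eqref{thm2-1} is at least $e^{-1}\beta^{-k}$. Now let $t\ge1/\beta$. For $\Re z\le1/t$ and $|\Im z-s|\le2\beta$,
\[
|2\beta-z|\ge\max\{\beta,|s|-2\beta\}\ge\tfrac14(\beta+|s|),
\]
so $h^*(s)\le4^k(\beta+|s|)^{-k}$. If $m(s)>\beta$, then $(\beta+|s|)^{-k}e^{-t\beta}$ is at most the term $s=0$. So Theorem~\ref{thm1} gives \eqref{thm2-1} for $(2\beta-\vA)^{-k}$. For integer $k$, we conclude with
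\[
\vA^{-k}=(2\beta\vA^{-1}-I)^k(2\beta-\vA)^{-k},\qquad\|2\beta\vA^{-1}-I\|\le3.
\]
Finally, \eqref{resM} gives $m(0)\ge1/M(0)$ and $m(s)\ge1/M(\max\{1,|s|\})$, and \eqref{main} follows.
\end{proof}

\begin{exa}
Let $k=1$. If $M$ has positive increase and $t=M(r)$ with $r\ge1$, then the term $s=r/\lambda$, $\lambda\ge1$, in \eqref{main} is at most $r^{-1}\lambda e^{-c\lambda^\alpha}\le C/r$. The terms $s\ge r$ are at most $1/r$. We recover the rate $1/M^{-1}(t)$ of \cite{BT,RSS}. If $M(s)=\max\{1,\log s\}$, then \eqref{main} reads
\[
\|S(t)\vA^{-1}\|\le Ce^{-2\sqrt t}.
\]
This is the rate of the normal semigroup in \cite[Example~5.2]{BCT}.
\end{exa}

\section{Optimality}\label{opt}

We have not tried to optimize the multiplicative constants in Theorem~\ref{thm2}. The dependence on $t$, on the other hand, cannot be improved for any resolvent bound.

\begin{prop}
Let $k\ge0$ be an integer.
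\begin{enumerate}
\item If the operator $\vA$ in Theorem~\ref{thm2} is normal, then $\|S(t)\vA^{-k}\|$ is at least $2^{-k}$ times the supremum in \eqref{thm2-1}, for all $t\ge0$.
\item For each nondecreasing $M:[0,\infty)\to(0,\infty)$, there is a contraction semigroup on $\ell^2$ which satisfies \eqref{resM} and
\[
\forall t\ge0,\quad\|S(t)\vA^{-k}\|\ge c\sup_{s\ge1}s^{-k}e^{-t/M(s)}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
For normal $\vA$ we have $\|S(t)\vA^{-k}\|=\sup_{\lambda\in\Sp(\vA)}|\lambda|^{-k}e^{t\Re\lambda}$, and $m(s)$ is the distance from $is$ to $\Sp(\vA)$.

1. Choose $\lambda\in\Sp(\vA)$ with $|\lambda-is|=m(s)$. Then $\Re\lambda\ge-m(s)$ and $|\lambda|\le|s|+m(s)\le2|s|+m(0)$.

2. Let $b=1/M(0)$, and let $\vA$ be diagonal with eigenvalues $\lambda_n=-1/M(n)+i(n+b)$, $n\ge1$. Then $|is-\lambda_n|\ge1/M(n)$ if $|s|\ge n$, and $|is-\lambda_n|\ge b$ if $|s|<n$. Hence \eqref{resM} holds. For $s\ge1$ and $n=\lceil s\rceil$, we have $\Re\lambda_n\ge-1/M(s)$ and $|\lambda_n|\le2(1+b)s$.
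\end{proof}

\begin{rmk}\label{Mmax}
Let $M$ be continuous and $r\ge1$. The inequality $s^{-1}e^{-t/M(s)}\le1/r$ holds for all $s\ge1$ if and only if $M(s)\log(r/s)\le t$ for all $s\in[1,r]$, that is, $M_{\max}(r)\le t$. So for $k=1$ the supremum in \eqref{main} equals $1/M_{\max}^{-1}(t)$.
\end{rmk}

\begin{rmk}
Estimate \eqref{main} fails on general Banach spaces, already for $M(s)=C(1+s)^\alpha$ and $k=1$, by the examples of \cite{BT}.
\end{rmk}

\section{Application to the wave equation with Dirichlet boundary condition}\label{appl}

\subsection{The general method}\label{method}

We use the abstract setting of \cite{AT} and \cite[Section~4.1]{BS}. Let $A$ be a positive, boundedly invertible, self-adjoint operator on a Hilbert space $H$. Let $\Lambda=A^{1/2}$, and let $V=D(\Lambda)$ with norm $\|\Lambda\cdot\|$. Let $U$ be a Hilbert space and $B\in\mathcal L(U;V^\star)$. The equation
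\[
u_{tt}+Au+BB^\star u_t=0
\]
is governed on $X=V\times H$ by the operator
\[
\vA(u,v)=(v,-Au-BB^\star v),\qquad D(\vA)=\{(u,v)\in V\times V;\ Au+BB^\star v\in H\}.
\]
For $x=(u,v)\in D(\vA)$ we have $\Re\langle\vA x,x\rangle=-\|B^\star v\|^2$, and $\vA^{-1}(f,g)=(-A^{-1}(g+BB^\star f),f)$ is bounded. Thus $\vA$ generates a contraction semigroup $S(t)$.

The next theorem takes the place of the interpolation and iteration steps of \cite{BS}. The weight need not be convex or monotone. For bounded $B$, other results of this kind are in \cite[Theorem~4.4]{CPSST} (power weights) and in \cite{ATr} (observation times depending on the frequency).

\begin{thm}\label{thmobs}
Let $T>0$ and let $\omega:\Sp(\Lambda)\to(0,1]$ be a Borel function such that
\begin{equation}\label{obs}
\forall x=(u,v)\in X,\quad\|x\|^2-\|S(T)x\|^2\ge\langle\omega(\Lambda)v,v\rangle_H.
\end{equation}
Then for each integer $k\ge1$ there are $c,C>0$ such that
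\[
\forall t\ge0,\quad\|S(t)\vA^{-k}\|\le C\sup_{\nu\in\Sp(\Lambda)}\nu^{-k}e^{-ct\omega(\nu)}.
\]
\end{thm}

\begin{proof}
For $s\in\R$, let $\Omega(s)$ be the infimum of $\omega(\nu)$ over the $\nu\in\Sp(\Lambda)$ with $\nu\le4(1+|s|)+\min\Sp(\Lambda)$. Let $x=(u,v)\in D(\vA)$ have norm $1$, and set $(f,g)=(is-\vA)x$ and $\eta=\|(f,g)\|$. Suppose that $\eta\le\eta_0$, where $\eta_0\in(0,1]$ is fixed below. We have
\[
isu-v=f,\qquad isv+Au+BB^\star v=g,\qquad\|B^\star v\|^2\le\eta.
\]
Pairing the second equation with $u$ gives
\[
1-\|v\|^2=\|\Lambda u\|^2=\langle g,u\rangle+\langle v,v+f\rangle-\langle B^\star v,B^\star u\rangle\le\|v\|^2+C\sqrt\eta.
\]
So $\|v\|^2\ge\frac13$ if $\eta_0$ is small enough, independently of $s$. The first equation gives $\|\Lambda v\|\le1+|s|$. Hence the spectral projection of $v$ on $(4(1+|s|),\infty)$ has norm at most $\frac14$, and $\langle\omega(\Lambda)v,v\rangle\ge\frac14\Omega(s)$.

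On the other hand, the derivative of $\tau\mapsto e^{-is\tau}S(\tau)x$ has norm at most $\eta$, so $1-\|S(T)x\|^2\le2T\eta$. By \eqref{obs}, $\eta\ge\Omega(s)/(8T)$.

Since $\Omega\le1$, we have in all cases $\eta\ge c\,\Omega(s)$, with $c=\min\{\eta_0,1/(8T)\}$. A point of $\Sp(\vA)\cap i\R$ lies on the boundary of the spectrum and is therefore an approximate eigenvalue. It follows that $m\ge c\,\Omega$. Every $\nu$ entering the definition of $\Omega(s)$ satisfies $\nu\le C(m(0)+|s|)$, so Theorem~\ref{thm2} gives the result.
\end{proof}

\subsection{Notation and known results}

Equation \eqref{wave} corresponds to $H=L^2(0,1)$, $A=-d^2/dx^2$, $V=H^1_0(0,1)$, $U=\C$ and $B^\star v=v(a)$. On $D(\vA)$ we then have
\[
\|\vA(u^0,u^1)\|^2=\|u^0_{xx}\|_{L^2(0,a)}^2+\|u^0_{xx}\|_{L^2(a,1)}^2+\|u^1_x\|_{L^2(0,1)}^2,
\]
which defines a norm equivalent to the one used in \cite{BS}.

We need some classical facts on continued fractions (see \cite{Ca}). Let $q_j$ be the denominators of the convergents of an irrational number $a$. Two consecutive ones are coprime and, for large $j$,
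\begin{equation}\label{cf}
\frac1{2q_j}<\|q_{j-1}a\|_\Z=\min_{1\le n<q_j}\|na\|_\Z<\frac1{q_j}.
\end{equation}
The Lagrange number $\ell(a)=\limsup_{n\to\infty}(n\|na\|_\Z)^{-1}$ is finite exactly when the partial quotients of $a$ are bounded. By Hurwitz's theorem, $\ell(a)\ge\sqrt5$, with equality exactly when they are eventually equal to $1$. Finally, $a$ is a Liouville number when $\log q_j/\log q_{j-1}$ is unbounded.

Jaffard, Tucsnak and Zuazua \cite{JTZ} proved that $\|S(t)\vA^{-1}\|=O(t^{-1/2})$ if $\ell(a)<\infty$, and $O(t^{-1/2+\eps})$ for almost every $a$. Resolvent estimates improve the latter to $O(t^{-1/2}(\log t)^{1+\eps})$; see Chill, Paunonen, Seifert, Stahn and Tomilov \cite[Section~6]{CPSST} and the related work \cite{RS}. Upper bounds for all irrational $a$ are given in \cite[Theorems~4.3.5 and 4.3.7]{BS}. The spectrum of $\vA$ and the basis properties of its root vectors are studied in \cite{CH,Ku}. A Riesz basis of eigenvectors describes the decay only up to multiplicative constants, and we shall not need one.

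\subsection{New results}

By \cite[Lemmas~4.3.10 and 4.3.11]{BS}, \eqref{obs} holds for \eqref{wave} with $\omega(n\pi)=c\sin^2(n\pi a)$. The following theorem shows that Theorem~\ref{thmobs} is sharp up to its two constants, and determines both of them.

\begin{thm}\label{thmwave}
Let $a\in(0,1)$ be irrational and let $k\ge1$ be an integer. The semigroup of \eqref{wave} satisfies
\[
\|S(t)\vA^{-k}\|\sim\max_{n\ge1}\frac{e^{-t\sin^2(n\pi a)}}{(n\pi)^k},\quad\text{as }t\to\infty.
\]
\end{thm}

\begin{cor}\label{corwave}
For every irrational $a\in(0,1)$,
\[
\limsup_{t\to\infty}\,t\,\|S(t)\vA^{-1}\|^2=\frac{\ell(a)^2}{2e\pi^4},\qquad
\liminf_{t\to\infty}\frac t{\log t}\|S(t)\vA^{-1}\|^2\le\frac1{2\pi^2}.
\]
\end{cor}

Thus the energy of smooth solutions is uniformly $O(1/t)$ if and only if $a$ has bounded partial quotients. The smallest value of the upper limit is $5/(2e\pi^4)$. It is attained exactly when the partial quotients are eventually $1$, for instance at $a=(\sqrt5-1)/2$.
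\medskip

We carry out the proof in a setting which also covers Section~\ref{others}. In Subsection~\ref{method}, assume that $U=\C$ and that $H$ has an orthonormal basis $(\phi_n)_{n\ge1}$ with $A\phi_n=\nu_n^2\phi_n$ and $B^\star\phi_n=\sqrt2\,b_n$, where
\begin{gather}
\label{H1}\nu_1\ge1,\qquad\nu_{n+1}-\nu_n\ge2,\qquad b_n\in[-1,1]\setminus\{0\},\qquad\liminf_{n\to\infty}b_n^2=0,\\
\label{H2}G(z)=\sum_{n\ge1}\frac{2b_n^2z}{z^2+\nu_n^2}\quad\text{is bounded on the line }\Re z=1.
\end{gather}
Note that $G(z)=zB^\star(z^2+A)^{-1}B$. Put $\nu_{-n}=-\nu_n$ and $b_{-n}=b_n$. For $n\in\Z\setminus\{0\}$, the function
\[
G_n(z)=G(z)-\frac{b_n^2}{z-i\nu_n}
\]
is holomorphic at $i\nu_n$ and purely imaginary on $i\R$. We define $g_n\in\R$ by $G_n(i\nu_n)=ig_n$.

\begin{prop}\label{spec}
Assume \eqref{H1}--\eqref{H2} and let $k\ge1$ be an integer.
\begin{enumerate}
\item There is $\eps_0>0$ such that, whenever $b_n^2\le\eps_0$, the function $1+G$ has exactly one zero $\lambda_n$ with $|\lambda_n-i\nu_n|\le2b_n^2$. Moreover,
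\begin{gather}
\label{eig}\Re\lambda_n=-\frac{b_n^2}{1+g_n^2}+O(b_n^4),\\
\label{equiv}\|S(t)\vA^{-k}\|\sim\max\big\{\nu_n^{-k}e^{t\Re\lambda_n};\ n\ge1,\ b_n^2\le\eps_0\big\}.
\end{gather}
\item Let $(\gamma_n)_{n\ge1}$ satisfy $cb_n^2\le\gamma_n\le b_n^2$ and $\gamma_n=b_n^2/(1+g_n^2)+O(|b_n|^3)$. Assume that, for some $p>0$ and all large $t$,
\begin{equation}\label{poly}
\max_{n\ge1}\nu_n^{-k}e^{-tb_n^2}\ge t^{-p}.
\end{equation}
Then $\|S(t)\vA^{-k}\|\sim\max_{n\ge1}\nu_n^{-k}e^{-t\gamma_n}$.
\end{enumerate}
\end{prop}

\begin{proof}
In Steps 1 to 5, the indices $n$ and $j$ run over $\Z\setminus\{0\}$. Constants do not depend on them, nor on the parameter $\eps$ below unless this is indicated.
\smallskip

\noindent{\bf Step 1.} The resolvent.\\
Let $\vA_0$ be the undamped generator and $R_0$ its resolvent. The vectors $e_n=2^{-1/2}(\phi_{|n|}/(i\nu_n),\phi_{|n|})$ form an orthonormal basis of $X$, and $\vA_0e_n=i\nu_ne_n$. We use the symmetric bilinear form $[x,y]=\sum_n\langle x,e_n\rangle\langle y,e_n\rangle$. For $z\notin\Sp(\vA_0)$, let $w=(z^2+A)^{-1}B1\in V$ and
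\[
r(z)=(w,zw)=\sum_n\frac{b_n}{z-i\nu_n}e_n.
\]
For $x=(u,v)\in V\times V$, the equation $(z-\vA)x=y$ amounts to $x=R_0(z)y-(B^\star v)r(z)$. Applying $B^\star$ to the second component gives $(1+G(z))B^\star v=[y,r(z)]$. Consequently, if $1+G(z)=0$, then $z$ is an eigenvalue of $\vA$ with eigenvector $r(z)$. Otherwise $z\notin\Sp(\vA)$, and we have the usual rank one perturbation formula
\begin{equation}\label{krein}
R(z)y=R_0(z)y-\frac{[y,r(z)]}{1+G(z)}\,r(z).
\end{equation}
In particular $[R(z)x,y]=[x,R(z)y]$, and by continuity this holds for all $z\notin\Sp(\vA)$.
\smallskip

\noindent{\bf Step 2.} Estimates near the imaginary axis.\\
By \eqref{H1}, the sets
\[
Q_n=\{z;\ |\Re z|\le1\text{ and }|\Im z-\nu_j|\ge1\text{ for all }j\ne n\}
\]
cover the strip $|\Re z|\le1$, and $\sum_{j\ne n}|z-i\nu_j|^{-2}\le C$ on $Q_n$. Hence $G_n'$ and $r_n(z)=\sum_{j\ne n}b_j(z-i\nu_j)^{-1}e_j$ are uniformly bounded on $Q_n$. Integrating $G_n'$ horizontally, from $\Re z=1$ and from $\Re z=0$, we get $|G_n(z)|\le C$ and $|\Re G_n(z)|\le C|\Re z|$ on $Q_n$. So there is $d\in(0,\frac12]$ such that
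\begin{equation}\label{Gn}
\tfrac12\le\Re(1+G_n)\le|1+G_n|\le C\quad\text{on }D_n=\{|z-i\nu_n|\le d\}\subset Q_n.
\end{equation}
Write $\zeta=z-i\nu_n$ and $\Delta_n(z)=\zeta(1+G(z))=\zeta(1+G_n(z))+b_n^2$. Then \eqref{krein} becomes
\[
R(z)y=\sum_{j\ne n}\frac{[y,e_j]}{z-i\nu_j}e_j+\frac{(1+G_n)[y,e_n]e_n-b_n[y,e_n]r_n-b_n[y,r_n]e_n-\zeta[y,r_n]r_n}{\Delta_n}.
\]
Therefore
\begin{equation}\label{Rbound}
\|R(z)\|\le1+C\,\frac{1+|\zeta|}{|\Delta_n(z)|},\quad\text{if }z\in Q_n\text{ and }\Delta_n(z)\ne0.
\end{equation}
This includes $z=i\nu_n$, which is not in $\Sp(\vA)$ since $R$ stays bounded near it. If $is\in Q_n$, then $|\Im\Delta_n(is)|=|s-\nu_n|$, and so $b_n^2\le|\Delta_n(is)|+C|s-\nu_n|\le C|\Delta_n(is)|$. Thus $\Sp(\vA)\cap i\R=\emptyset$ and
\begin{equation}\label{axis}
\|R(is)\|\le C+\frac C{|s-\nu_n|+b_n^2},\quad\text{if }is\in Q_n.
\end{equation}

\noindent{\bf Step 3.} The slow eigenvalues.\\
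Let $0<\eps\le\eps_0=d/4$ and $\vN_\eps=\{n;\ b_n^2\le\eps\}$. For $n\in\vN_\eps$, \eqref{Gn} gives $|\zeta(1+G_n)|\ge d/2\ge2b_n^2$ on $\partial D_n$. Hence $|\Delta_n|\ge d/4$ there, and by \eqref{Rbound},
\begin{equation}\label{circle}
\|R(z)\|\le C\quad\text{on }\partial D_n.
\end{equation}
By Rouch\'e's theorem, $\Delta_n$ has exactly one zero $\lambda_n$ in $D_n$, and it is simple. It satisfies
\[
\lambda_n-i\nu_n=-\frac{b_n^2}{1+G_n(\lambda_n)}.
\]
With \eqref{Gn}, this gives
\begin{equation}\label{size}
cb_n^2\le-\Re\lambda_n\le|\lambda_n-i\nu_n|\le2b_n^2.
\end{equation}
Then $G_n(\lambda_n)=ig_n+O(b_n^2)$, and \eqref{eig} follows. Since $G(\bar z)=\overline{G(z)}$, we have $\lambda_{-n}=\overline{\lambda_n}$.
\smallskip

\noindent{\bf Step 4.} The slow eigenvectors are almost orthonormal.\\
For $n\in\vN_\eps$, set $\alpha_n=(\lambda_n-i\nu_n)/b_n$, so that $0<|\alpha_n|\le2\sqrt\eps$, and
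\[
\vphi_n=\alpha_nr(\lambda_n)=e_n+\alpha_n\sum_{j\ne n}\frac{b_j}{\lambda_n-i\nu_j}e_j.
\]
We use Hilbert's inequality in the form of Montgomery and Vaughan \cite{MV}: if real numbers $\nu_n$ are at mutual distances at least $\delta$, then the matrix with entries $1/(\nu_n-\nu_j)$ off the diagonal and $0$ on it has norm at most $\pi/\delta$ on $\ell^2$. For $j\ne n$,
\[
\frac1{\lambda_n-i\nu_j}=\frac1{i(\nu_n-\nu_j)}+O\big(|\nu_n-\nu_j|^{-2}\big),
\]
and the error matrix is bounded on $\ell^2$ by Schur's test. So the operator $W:\ell^2(\vN_\eps)\to X$, $(y_n)\mapsto\sum y_n\vphi_n$, has norm at most $1+C\sqrt\eps$. The same is true of its transpose $x\mapsto([x,\vphi_n])_{n\in\vN_\eps}$.

The symmetry of $R$ gives $[R(z)x,\vphi_n]=(z-\lambda_n)^{-1}[x,\vphi_n]$. Taking $x=\vphi_j$, we see that $[\vphi_j,\vphi_n]=0$ for $j\ne n$. By uniqueness of Laplace transforms, we also get $[S(t)x,\vphi_n]=e^{t\lambda_n}[x,\vphi_n]$. Thus the closed subspace
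\[
Y=\{x\in X;\ [x,\vphi_n]=0\text{ for all }n\in\vN_\eps\}
\]
is invariant under $S(t)$ and $R(z)$. Finally, $[\vphi_n,\vphi_n]=1+O(\eps)$. So for small $\eps$ we may define the bounded operator
\[
\Pi x=\sum_{n\in\vN_\eps}\frac{[x,\vphi_n]}{[\vphi_n,\vphi_n]}\vphi_n.
\]
Then $x-\Pi x\in Y$ for every $x\in X$, and
\begin{equation}\label{slow}
\|S(t)\vA^{-k}\Pi\|\le(1+C\sqrt\eps)\max_{n\in\vN_\eps}|\lambda_n|^{-k}e^{t\Re\lambda_n}.
\end{equation}

\noindent{\bf Step 5.} Exponential decay on $Y$.\\
Let $y\in Y$ and $n\in\vN_\eps$. As $[y,r(\lambda_n)]=0$, \eqref{krein} shows that the singularity of $R(z)y$ at $\lambda_n$ is removable. By \eqref{circle} and the maximum principle, $\|R(z)y\|\le C\|y\|$ on $D_n$.

If $is$ lies in none of these discs, choose $j$ with $is\in Q_j$. Then $b_j^2>\eps$ or $|s-\nu_j|>d$, and \eqref{axis} gives $\|R(is)\|\le C/\eps$. Hence the generator of the restriction of $S(t)$ to $Y$ has a resolvent bounded by $C/\eps$ on $i\R$. By Theorem~\ref{thm2} with $k=0$, this restriction has norm at most $Ce^{-c\eps t}$.
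\smallskip

\noindent{\bf Step 6.} Proof of the two equivalences.\\
Let $\rho_\eps(t)=\max\{\nu_n^{-k}e^{t\Re\lambda_n};\ n\ge1,\ b_n^2\le\eps\}$. For these $n$, $\lambda_n$ is an eigenvalue and $\big||\lambda_n|/\nu_n-1\big|\le2\eps$. With \eqref{slow} and Step~5, we find for small $\eps$
\begin{equation}\label{sandwich}
\frac{\rho_\eps(t)}{(1+2\eps)^k}\le\|S(t)\vA^{-k}\|\le\frac{1+C\sqrt\eps}{(1-2\eps)^k}\rho_\eps(t)+C_\eps e^{-c\eps t}.
\end{equation}
By \eqref{size} and $\liminf b_n^2=0$, the function $\rho_\eps$ decays more slowly than any exponential. The terms of $\rho_{\eps_0}(t)$ with $b_n^2>\eps$ are at most $e^{-c\eps t}$, so $\rho_\eps(t)=\rho_{\eps_0}(t)$ for large $t$. We divide \eqref{sandwich} by $\rho_{\eps_0}(t)$, let $t\to\infty$ and then $\eps\to0$. This proves \eqref{equiv}.

For assertion 2, we compare $\rho_{\eps_0}(t)$ with $\max_n\nu_n^{-k}e^{-t\gamma_n}$, which is at least $t^{-p}$ for large $t$. In both maxima, the terms with $b_n^2>t^{-3/4}$ are at most $e^{-ct^{1/4}}=o(t^{-p})$. For the other terms, \eqref{eig} gives $t|\Re\lambda_n+\gamma_n|\le Ct|b_n|^3\le Ct^{-1/8}$. So the two maxima are equivalent.
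\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmwave}]
Here $\nu_n=n\pi$, $\phi_n(x)=\sqrt2\sin(\nu_nx)$ and $b_n=\sin\theta_n$, with $\theta_n=\nu_na$. Since $a$ is irrational, \eqref{H1} holds. Solving $z^2w-w''=\delta_a$ with $w(0)=w(1)=0$, we find
\begin{equation}\label{G1}
G(z)=zw(a)=\frac{\sinh(az)\sinh((1-a)z)}{\sinh z},
\end{equation}
and \eqref{H2} follows. Moreover,
\begin{equation}\label{Gloc}
G(i\nu_n+\zeta)=\frac{\sinh(a\zeta+i\theta_n)\sinh((1-a)\zeta-i\theta_n)}{\sinh\zeta}.
\end{equation}
Expanding at $\zeta=0$, we get
\begin{equation}\label{gn}
g_n=(1-2a)\sin\theta_n\cos\theta_n=O(|b_n|).
\end{equation}
For $t\ge1$, Dirichlet's approximation theorem provides $1\le n\le\sqrt t$ with $\|na\|_\Z\le t^{-1/2}$. For this $n$ we have $tb_n^2\le\pi^2$, so \eqref{poly} holds. We apply assertion 2 of Proposition~\ref{spec} with $\gamma_n=b_n^2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corwave}]
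By Theorem~\ref{thmwave}, we may replace $\|S(t)\vA^{-1}\|^2$ by
\[
E(t)=\max_{n\ge1}(n\pi)^{-2}e^{-2tb_n^2}.
\]
The function $t\mapsto t(n\pi)^{-2}e^{-2tb_n^2}$ tends to $0$ at infinity. Its maximum is $(2e\pi^2n^2b_n^2)^{-1}$, attained at $t=1/(2b_n^2)$. Now $\limsup_n(n|b_n|)^{-1}=\ell(a)/\pi>0$, and $b_n\to0$ along any sequence realizing this upper limit. Hence
\[
\limsup_{t\to\infty}tE(t)=\limsup_{n\to\infty}\frac1{2e\pi^2n^2b_n^2}=\frac{\ell(a)^2}{2e\pi^4}.
\]
Next, let $t_j=q_j^2\log q_j$ with $j$ large. For $n<q_j$, \eqref{cf} gives $|b_n|\ge2\|na\|_\Z\ge1/q_j$, so $e^{-2t_jb_n^2}\le q_j^{-2}$. For $n\ge q_j$ we use $n^{-2}\le q_j^{-2}$. Therefore
\begin{equation}\label{tj}
E(t_j)\le\frac1{\pi^2q_j^2}\le\frac{\log t_j}{2\pi^2t_j},
\end{equation}
which is the second assertion.
\end{proof}

\begin{rmk}\label{compare}
The estimates of \cite[Theorem~4.3.5]{BS} have the form $\|S(t)\vA^{-1}\|^2\le f(t)$, where either $f$ is a multiple of a negative power of $t+1$, or $(t+1)f(t)$ is nondecreasing. Let $a$ be a Liouville number, and take a subsequence along which $\log q_{j-1}=o(\log q_j)$. By \eqref{cf}, $E(q_j^2)\ge cq_{j-1}^{-2}$. This excludes the first case. In the second case it gives
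\[
f(t_j)\ge\frac c{q_{j-1}^2\log q_j}=t_j^{-o(1)}.
\]
By \eqref{tj}, the true value at these times is $O(t_j^{-1}\log t_j)$.
\end{rmk}

\section{Other applications}\label{others}

In this section $a\in(0,1)$ is irrational, $k\ge1$ is an integer, $H=L^2(0,1)$ and $B^\star v=v(a)$.

\subsection{Wave equation with mixed boundary condition}

Let the right end of the string be free:
\begin{equation}\label{mixed}
u_{tt}-u_{xx}+\delta_au_t(t,a)=0,\qquad u(t,0)=u_x(t,1)=0.
\end{equation}
Upper bounds for the decay are given in \cite{AHT} for almost every $a$, and in \cite[Section~5.1]{BS} for all irrational $a$. Let $\nu_n=(n-\frac12)\pi$ and $\theta_n=\nu_na$, for $n\ge1$.

\begin{thm}
There is $\eps_0>0$ such that, whenever $\sin^2\theta_n\le\eps_0$, the equation
\[
\sinh\zeta+\sinh(a\zeta+i\theta_n)\sinh((1-a)\zeta-i\theta_n)=0
\]
has exactly one root $\zeta_n$ with $|\zeta_n|\le2\sin^2\theta_n$. We have $\Re\zeta_n=-\sin^2\theta_n+O(\sin^4\theta_n)$, and the semigroup of \eqref{mixed} satisfies
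\[
\|S(t)\vA^{-k}\|\sim\max\big\{\nu_n^{-k}e^{t\Re\zeta_n};\ n\ge1,\ \sin^2\theta_n\le\eps_0\big\}.
\]
If $a$ is not a Liouville number, this simplifies to $\|S(t)\vA^{-k}\|\sim\max_{n\ge1}\nu_n^{-k}e^{-t\sin^2\theta_n}$.
\end{thm}

\begin{proof}
We have $\phi_n(x)=\sqrt2\sin(\nu_nx)$, $b_n=\sin\theta_n\ne0$ and
\[
G(z)=\frac{\sinh(az)\cosh((1-a)z)}{\cosh z}.
\]
Since $(\theta_n)$ is dense modulo $\pi$, \eqref{H1} and \eqref{H2} hold. As $\cosh(i\nu_n+w)=i\sin\nu_n\sinh w$, formulas \eqref{Gloc} and \eqref{gn} remain valid. Assertion 1 of Proposition~\ref{spec} gives the first part, with $\zeta_n=\lambda_n-i\nu_n$.

Suppose now that $a$ is not a Liouville number. Then neither is $a/2$, and the denominators of the convergents of $a/2$ satisfy $q_j\le Cq_{j-1}^N$ for some $N$. For large $t$, choose $j$ with $q_{j-1}<\sqrt t\le q_j$. One of $q_{j-1}$ and $q_j$ is odd; write it as $2n-1$. Then $n\le Ct^{N/2}$ and, by \eqref{cf},
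\[
|b_n|\le\pi\|(2n-1)a/2\|_\Z\le\pi t^{-1/2}.
\]
So \eqref{poly} holds, and assertion 2 applies with $\gamma_n=b_n^2$.
\end{proof}

\subsection{Bernoulli--Euler beam with pointwise damping}

Our last model is the hinged beam
\begin{equation}\label{beam}
u_{tt}+u_{xxxx}+\delta_au_t(t,a)=0,\qquad u=u_{xx}=0\ \text{ at }x=0\text{ and }x=1.
\end{equation}
Upper bounds for its decay are given in \cite{ATb} and \cite[Section~5.2]{BS}. In the exact rate, the non-oscillating part of the Green function slightly weakens the damping of each mode.

\begin{thm}
The semigroup of \eqref{beam} satisfies
\[
\|S(t)\vA^{-k}\|\sim\max_{n\ge1}\frac1{(n\pi)^{2k}}\exp\Big(-\frac{t\sin^2(n\pi a)}{1+c_n^2}\Big),\quad\text{where }
c_n=\frac{\sinh(n\pi a)\sinh(n\pi(1-a))}{2n\pi\sinh(n\pi)}.
\]
\end{thm}

\begin{proof}
Here $\nu_n=n^2\pi^2$ and $b_n=\sin(n\pi a)$, so \eqref{H1} holds. For $s\in\R$ and $n\ge1$ we have $|s\pm\nu_n|\ge(\sqrt{|s|}-n\pi)^2$. Hence
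\[
|G(1+is)|\le C\sum_{n\ge1}\frac1{1+(\sqrt{|s|}-n\pi)^2}\le C,
\]
which is \eqref{H2}. Denote by $G_{\rm D}$ the function \eqref{G1}. Splitting each term of the series \eqref{H2} into partial fractions, we find
\[
G(i\kappa^2)=\frac{G_{\rm D}(i\kappa)-iG_{\rm D}(\kappa)}{2\kappa},\quad\text{for }\kappa\in(0,\infty)\setminus\pi\Z.
\]
We subtract $b_n^2/(i(\kappa^2-n^2\pi^2))$ and let $\kappa\to n\pi$. Using \eqref{gn} for $G_{\rm D}$, we obtain
\[
g_n=\frac{b_n^2}{4n^2\pi^2}+\frac{(1-2a)b_n\cos(n\pi a)}{2n\pi}-c_n=-c_n+O(|b_n|).
\]
Since $(c_n)$ is bounded, $\gamma_n=b_n^2/(1+c_n^2)$ meets the requirements of assertion 2 of Proposition~\ref{spec}. Condition \eqref{poly} follows from Dirichlet's theorem, as in the proof of Theorem~\ref{thmwave}.
\end{proof}

\end{document}
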